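\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hig}{\mathrm{Hig}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
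\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\title[Smooth structures that no field theory can detect]{Exotic smooth structures that no $4$-dimensional topological field theory can detect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many homeomorphic, pairwise non-diffeomorphic closed oriented $4$-manifolds on which all $4$-dimensional topological field theories agree. We do not assume that the theories are semisimple, unitary or extended. The result holds over every field, and indeed for every functor from the bordism category to finitely generated modules over a commutative ring. Each such functor confuses our manifolds with a stabilized $K3$ surface, yet an adjunction inequality tells their universal covers apart. The key step is that a field theory depends on a surgery loop only through the finite quotients of the fundamental group.

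Using the congruence subgroup property of $\SL_3(\ZZ)$, we also obtain arbitrarily large finite families of this kind whose fundamental group is linear.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of results}
Donaldson theory was one of the models for Atiyah's axioms~\cite{Atiyah}, and it is a basic question how much of the smooth topology of $4$-manifolds these axioms can capture. Reutter~\cite{Reutter} proved that a \emph{semisimple} oriented field theory takes equal values on homeomorphic closed $4$-manifolds. The search has since moved to non-semisimple theories, in particular in positive characteristic~\cite{CGHP,DH}. To our knowledge, it has remained possible that all field theories taken together distinguish all smooth structures. We prove that they do not.

By a \emph{finite theory} we mean any functor from the oriented bordism category $\Bord_4$ to finitely generated modules over a commutative ring (Definition~\ref{def:finite}). Every topological field theory over any field is a finite theory. Our results also apply to theories valued in super vector spaces, perfect complexes or finite spectra, and to extended theories (Example~\ref{exm:targets}).

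\begin{maintheorem}\label{thm:main}
There are an integer $m$ and an infinite family $\{X_k\}$ of closed connected oriented smooth $4$-manifolds with the following properties.
\begin{enumerate}
\item Any two of them are related by an orientation-preserving homeomorphism.
\item No two of them are diffeomorphic, and neither are their universal covers.
\item Every finite theory $Z$ satisfies
\[Z(X_k)=Z\bigl(K3\#^m(S^2\times S^2)\bigr)\qquad\text{for all }k.\]
The same holds after connected sum with any connected bordism.
\item They have no non-trivial connected finite covers.
\end{enumerate}
\end{maintheorem}

Theorem~\ref{thm:main} is proven in Section~\ref{sec:main}. In~\cite{Reutter}, semisimplicity is used to cancel summands $S^2\times S^2$ from a stable diffeomorphism. We never cancel such a summand. Instead we build manifolds that every field theory treats as already stabilized, although gauge theory on their universal covers does not. This rests on the following general property of field theories, proven in Section~\ref{sec:loops}. For a connected spin bordism $W$ and $g\in\pi_1(W)$, let $W_g$ be the result of spin surgery on a loop representing $g$.

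\begin{maintheorem}\label{thm:loops}
Let $W$ be a connected $4$-dimensional bordism with a spin structure. If $g,g'\in\pi_1(W)$ have the same image in every finite quotient of $\pi_1(W)$, then $Z(W_g)=Z(W_{g'})$ for every finite theory $Z$.
\end{maintheorem}

In particular, if $g$ dies in every finite quotient, then no field theory distinguishes $W_g$ from $W\#(S^2\times S^2)$.

\subsection{Linear fundamental groups}
The fundamental group in Theorem~\ref{thm:main} is far from residually finite. In Section~\ref{sec:linear} we show that field theories also miss smooth structures when the fundamental group is linear.

\begin{maintheorem}\label{thm:linear}
For every $n$ there is a closed oriented topological $4$-manifold with $n$ pairwise non-diffeomorphic smooth structures on which all finite theories agree, and whose fundamental group is a free product of finitely many polycyclic groups. In particular, this group is linear and residually finite.
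\end{maintheorem}

These smooth structures are told apart by the Seiberg--Witten invariants of double covers that are singled out by the fundamental group. Thus classical gauge theory detects exotic pairs which escape every theory satisfying Atiyah's axioms.

Our results have two limits. They do not say that field theories fail on \emph{every} exotic pair. Moreover, our examples are not simply connected, and both constructions use the fundamental group in an essential way. We leave the following open.

\begin{question}
Are there two non-diffeomorphic, homeomorphic, simply connected closed $4$-manifolds on which all finite theories agree?
\end{question}

\subsection{Related work}
The earlier obstructions to detecting smooth structure in dimension four concern restricted classes of theories: unitary ones in~\cite{FKNSWW}, and semisimple ones in~\cite{Reutter,RSP}. Novey~\cite{Novey} shows that semisimple theories can miss the homotopy type of simply connected manifolds in dimensions at least six. Reutter and Schommer-Pries~\cite{RSP} give a non-simply connected $4$-manifold that their type-$1$ finite path integral theories cannot tell from $S^4$. They also show that unoriented semisimple theories do detect some non-orientable exotic pairs.

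The closest result for arbitrary theories is due to Gripaios and Randal-Williams~\cite{GRW}: no field theory detects a $(4k-1)$-dimensional homotopy sphere that bounds a parallelizable manifold. The idea of constraining a field theory by the residual finiteness of linear groups is theirs, and Proposition~\ref{prop:closure} is a version of it. Funar~\cite{Funar} used matrices that are conjugate in all congruence quotients, a phenomenon going back to Stebe~\cite{Stebe}, to find torus bundles with equal Turaev--Viro invariants. Section~\ref{sec:bundles} is a $4$-dimensional analogue of his construction.

The smooth structures in Theorem~\ref{thm:main} come from Fintushel--Stern knot surgery~\cite{FS}. Davis, Hayden, Huang, Ruberman and Sunukjian~\cite{DHHRS} distinguished closed $4$-manifolds by the genera of surfaces in an infinite cover, and we follow that strategy. The use of finite covers in Theorem~\ref{thm:linear} follows Kotschick, Morgan and Taubes~\cite{KMT}.

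\subsection{Outline}
Section~\ref{sec:finite} introduces finite theories, shows that they are continuous for the profinite topology (Proposition~\ref{prop:closure}), and deduces Theorem~\ref{thm:loops}. In Section~\ref{sec:main} we construct the manifolds $X_k$, evaluate all finite theories on them (Proposition~\ref{prop:invisible}), and prove an adjunction inequality in their universal covers (Proposition~\ref{prop:adjunction}). Section~\ref{sec:linear} contains the proof of Theorem~\ref{thm:linear}.

\section{Finite theories see only finite quotients}\label{sec:finite}

\subsection{Background}\label{sec:background}
Manifolds are smooth and oriented unless we say otherwise. The objects of $\Bord_4$ are closed $3$-manifolds, and its morphisms are compact bordisms up to orientation-preserving diffeomorphism relative to the boundary. Mapping cylinders define a homomorphism $\pi_0\mathrm{Diff}^+(Y)\to\Aut_{\Bord_4}(Y)$.

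Homotopic links of circles in the interior of a $4$-manifold are isotopic. \emph{Surgery} on a framed circle replaces its neighbourhood $S^1\times D^3$ by $D^2\times S^2$. In a spin $4$-manifold $W$, exactly one of the two framings of a circle allows the spin structure to extend over the trace of the surgery. We call surgery with this framing \emph{spin surgery}. The resulting spin manifold $W_g$ depends only on the conjugacy class $g$ of the circle, and $W_1\cong W\#(S^2\times S^2)$. See~\cite[Sec.~5.2]{GS}.

The \emph{profinite topology} on a group has as a basis the cosets of the finite-index normal subgroups.

Let $X$ be a closed connected $4$-manifold with $b^+>1$. For each spin$^c$ structure $\fs$, the Seiberg--Witten invariant gives a linear map $\SW_{X,\fs}:\Lambda^*H_1(X;\ZZ)\to\ZZ$, defined up to an overall sign. We use five known facts.
\begin{itemize}
\item[(SW1)] If $X$ is symplectic, then $\SW_{X,\fs}(1)=\pm1$ for some $\fs$ with $c_1(\fs)$ the canonical class~\cite{Taubes}.
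\item[(SW2)] If $Q$ is a rational homology $4$-sphere with a spin$^c$ structure $\mathfrak t$, then $\SW_{X\#Q,\fs\#\mathfrak t}(1)=\pm\SW_{X,\fs}(1)$~\cite[Prop.~2 and its proof]{KMT}.
\item[(SW3)] If $\SW_{X,\fs}(1)\neq0$, then every closed connected embedded surface $F$ of genus $g\geq1$ with $F\cdot F\geq0$ satisfies $2g-2\geq F\cdot F+|\langle c_1(\fs),F\rangle|$~\cite{KM,MST}.
\item[(SW4)] If $X$ is a connected sum of two manifolds with $b^+>0$, then $\SW_{X,\fs}=0$ for all $\fs$~\cite{Witten}.
\item[(SW5)] Let $X'$ be obtained by surgery on a circle $c$ that is primitive in $H_1(X;\ZZ)$ modulo torsion. Then spin$^c$ structures $\fs$ on $X$ and $\fs'$ on $X'$ correspond bijectively, and $\SW_{X',\fs'}(a)=\pm\SW_{X,\fs}(c\wedge a)$ for $a\in\Lambda^*H_1(X;\ZZ)$~\cite[Sec.~2]{OS}.
\end{itemize}

\subsection{Finite theories}

\begin{definition}\label{def:finite}
A \emph{finite theory} is a functor from $\Bord_4$ to the category of finitely generated modules over some commutative ring. It need not be monoidal. Two bordisms $W,W':M_-\to M_+$ are \emph{indistinguishable}, written $W\sim W'$, if $Z(W)=Z(W')$ for every finite theory $Z$.
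\end{definition}

\begin{example}\label{exm:targets}
A symmetric monoidal functor from $\Bord_4$ to vector spaces has dualizable, hence finite-dimensional, values. So it is a finite theory. More generally, let $Z$ be a functor from $\Bord_4$ to a category that is linear over a commutative ring and has finitely generated morphism modules. Then $\Hom(Z(M_-),Z(-))$ is a finite theory, and evaluating it on $\id_{Z(M_-)}$ shows that $W\sim W'$ implies $Z(W)=Z(W')$. This covers finite-dimensional super vector spaces, perfect complexes over a Noetherian ring, and finite spectra. An extended theory is covered whenever its restriction to closed $3$-manifolds and their bordisms is.
\end{example}

\begin{remark}\label{rem:gluing}
The relation $\sim$ is preserved by composition of bordisms. It is also preserved by disjoint union, because $Z(-\sqcup M)$ is a finite theory whenever $Z$ is. Hence replacing a codimension zero submanifold of a bordism by an indistinguishable one gives an indistinguishable bordism.
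\end{remark}

\subsection{Finite theories are profinitely continuous}
The next proposition is the only place where we use a property of finite theories other than functoriality. Its proof is that of Malcev's theorem on the residual finiteness of linear groups~\cite{Malcev}.

\begin{prop}\label{prop:closure}
Let $\Gamma$ be a finitely generated group and $\rho:\Gamma\to\Aut_{\Bord_4}(Y)$ a homomorphism. Given bordisms $W_-:M_-\to Y$ and $W_+:Y\to M_+$, put
\[W(g)=W_+\circ\rho(g)\circ W_-.\]
Suppose that $W(g)=W$ for all $g$ in a subset $\mathcal C\subset\Gamma$. Then $W(g')\sim W$ for every $g'$ in the profinite closure of $\mathcal C$.
\end{prop}

\begin{proof}
Let $Z$ be a finite theory over a ring $R$. Suppose that $u=Z(W(g'))v-Z(W)v$ is non-zero for some $v\in Z(M_-)$.

The group $\Gamma$ acts on $Z(Y)$. Choose a finite generating set of $Z(Y)$ that contains $Z(W_-)v$. Express the action of finitely many generators of $\Gamma$, and of their inverses, by matrices with respect to this set. Let $R_0\subset R$ be the subring generated by their entries, and let $V$ be the $R_0$-span of the generating set. Then $V$ is $\Gamma$-invariant, and $V'=Z(W_+)V$ is a finitely generated $R_0$-module containing $u$.

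The ring $R_0$ is Noetherian. Choose a maximal ideal $\fm$ containing the annihilator of $u$. By Krull's intersection theorem, $u\notin\fm^eV'$ for some $e$. The field $R_0/\fm$ is finitely generated as a ring, hence finite, so $V/\fm^eV$ is finite. The kernel $\Lambda$ of the action of $\Gamma$ on $V/\fm^eV$ therefore has finite index. Choose $g\in\mathcal C\cap g'\Lambda$. Then
\[Z(W(g'))v\equiv Z(W(g))v=Z(W)v\pmod{\fm^eV'},\]
which contradicts the choice of $e$.
\end{proof}

\subsection{Surgery on loops}\label{sec:loops}
To apply Proposition~\ref{prop:closure}, we show that all the bordisms $W_g$ arise by regluing along one fixed $3$-manifold.

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
Write $W:M_-\to M_+$. Choose a surjection $w\mapsto\bar w$ from a free group $\Gamma=\langle x_1,\dots,x_n\rangle$ onto $\pi_1(W)$. In the interior of $W$, embed a wedge of $n+1$ circles representing $\bar x_1,\dots,\bar x_n$ and $1$. Its regular neighbourhood $H$ is a boundary sum of $n+1$ copies of $S^1\times D^3$. Write $\pi_1(H)=\langle x_1,\dots,x_n,t\rangle$, where $t$ maps to $1\in\pi_1(W)$. Let $c$ be a circle in the interior of $H$ representing $t$.

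Sliding the last $1$-handle over the $i$-th gives an orientation-preserving diffeomorphism $\phi_i$ of $H$ that fixes the base point and each class $x_j$, and sends $t$ to $tx_i$. Twisting a $1$-handle by the non-trivial loop in $\mathrm{SO}(3)$ acts trivially on $\pi_1(H)$, and changes a spin structure by the class dual to the cocore. After composing with such twists, we may assume that $\phi_i$ preserves the spin structure inherited from $W$. Since $\Gamma$ is free, the assignment $x_i\mapsto\phi_i$ extends to a homomorphism $w\mapsto\phi_w$, and $\phi_w$ sends $t$ to $tw$.

The circle $\phi_w(c)$ represents $\bar w$ in $W$, and $\phi_w$ carries the spin framing of $c$ to that of $\phi_w(c)$. If $H_t$ denotes the result of spin surgery on $c\subset H$, it follows that
\[W_{\bar w}\cong(W\setminus\operatorname{int}H)\cup_{\phi_w|\partial H}H_t .\]
This has the form $W(w)$ of Proposition~\ref{prop:closure}, with $Y=M_-\sqcup\partial H$. The bordism $W(w)$ equals $W_g$ on the preimage $\mathcal C\subset\Gamma$ of $g$.

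Let $w'$ be a preimage of $g'$ and let $\Lambda\subset\Gamma$ be a normal subgroup of finite index. The image $\bar\Lambda$ is normal of finite index in $\pi_1(W)$, so $g\in g'\bar\Lambda$ by hypothesis. Hence $w'\Lambda$ meets $\mathcal C$. Thus $w'$ lies in the closure of $\mathcal C$, and $W_{g'}\sim W_g$.
\end{proof}

\section{Infinitely many smooth structures are invisible to all field theories}\label{sec:main}

\subsection{The manifolds $X_k$}\label{sec:construction}
We start from a family of symplectic manifolds with fundamental group $\ZZ^2$, and then amalgamate this group with copies of Higman's group.

\subsubsection*{Knot surgery}
The $K3$ surface contains two disjoint copies $N$ and $N'$ of Gompf's nucleus. It has a symplectic form with trivial canonical class for which the square zero tori $T\subset N$ and $f\subset N'$ are symplectic~\cite{GM,Gompf}. The nucleus is simply connected and its boundary is a homology sphere. It has the even unimodular intersection form of rank two, and its torus has simply connected complement.

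For $k\geq0$, let $N_k$ be obtained from $N$ by knot surgery~\cite{FS} along $T$ with the torus knot $T(2,2k+1)$. This knot is fibered of genus $k$, and $N_0=N$. We keep the name $T$ for a parallel copy of the torus in $N_k$. The manifold $K3_k=(K3\setminus N)\cup N_k$ is symplectic, with canonical class dual to $2k[T]$. In particular it is spin. So $N_k$ is simply connected and has the same intersection form as $N$. By Freedman's classification~\cite{Freedman,Boyer}, the identity of $\partial N$ extends to a homeomorphism $N\to N_k$.

Let $E_k$ be the symplectic sum~\cite{Gompf} of $K3_k$ and $T^2\times T^2$ along $f$ and $T^2\times\mathrm{pt}$:
\[E_k=(K3_k\setminus\nu f)\cup\bigl(T^2\times(T^2\setminus D)\bigr).\]
Here $\nu f$ is a tubular neighbourhood, and $D$ is a small disk in the second factor, which we call the \emph{base}. We keep the name $f$ for a fiber $T^2\times\mathrm{pt}$ of the product part. The canonical class of $E_k$ is dual to $2[f]+2k[T]$, and $E_k$ is spin with $\chi=24$ and $\sigma=-16$. Fix a spin structure on $E_0\setminus N$ and extend it over each $N_k$.

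Extend the projection to the base over all of $E_k$ by mapping $K3_k\setminus\nu f$ into $D$. Since $K3_k\setminus\nu f$ is simply connected, this map identifies $\pi_1(E_k)$ with the fundamental group $\ZZ^2=\langle x,y\rangle$ of the base. The universal cover $\widetilde E_k$ is therefore pulled back from $\RR^2$. A \emph{block} is the part of $\widetilde E_k$ over a square in $\RR^2$ that contains a lift of $D$ and whose boundary misses all lifts of $D$. By van Kampen's theorem, blocks are simply connected.

\subsubsection*{Higman's group}
Let
\[\Hig=\langle a_0,a_1,a_2,a_3\mid r_0,r_1,r_2,r_3\rangle,\qquad r_i=a_{i+1}^{-1}a_ia_{i+1}a_i^{-2}\quad(i\in\ZZ/4).\]
This group has no non-trivial finite quotient, and $a_0$ has infinite order~\cite{Higman}. Its presentation complex is aspherical~\cite{DV}. Fix a spin structure on $\#^4(S^1\times S^3)$, and let $\Sigma$ be the result of spin surgery on $r_0,\dots,r_3$. Then $\pi_1(\Sigma)=\Hig$.

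\subsubsection*{Amalgamation}
Let $E_k'$ be obtained from $E_k$ by spin surgery on circles representing $x$ and $y$, chosen away from $N_k$. This is a simply connected spin manifold with the intersection form of $K3\#^2(S^2\times S^2)$. By Wall's theorem~\cite{Wall}, we can fix $m\geq3$ such that
\begin{equation}\label{eq:Wall}
E_0'\#^{m-2}(S^2\times S^2)\cong K3\#^m(S^2\times S^2).
\end{equation}

\begin{definition}\label{def:X}
Put $z_1=y$ and $z_2=\dots=z_m=x$. Let $b_j$ denote the element $a_0$ in the $j$-th copy of $\Sigma$ in $E_k\#^m\Sigma$. We define $X_k$ to be the result of spin surgery on $E_k\#^m\Sigma$ along the $m$ loops $z_jb_j^{-1}$.
\end{definition}

We perform all sums and surgeries outside the nucleus, in a way that does not depend on $k$. Then $X_k=(X_0\setminus N)\cup N_k$, so all the $X_k$ are homeomorphic.

Their fundamental group $G$ is the fundamental group of a finite $2$-complex $L$. This complex is built from the torus $T^2$ by attaching $4m$ edges, one for each generator of each copy of $\Hig$, and $5m$ two-cells, one for each relator $r_i$ of each copy and one for each word $z_jb_j^{-1}$.

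\begin{lemma}\label{lem:group}
The complex $L$ is aspherical, the map $\ZZ^2\to G$ is injective, and $G$ has no non-trivial finite quotient.
\end{lemma}

\begin{proof}
Up to homotopy, $L$ is obtained by gluing $m$ copies of the presentation complex of $\Hig$ to $T^2$, identifying the circles $b_j$ and $z_j$. These circles have infinite order on both sides. So $L$ is a graph of aspherical spaces with $\pi_1$-injective edge spaces, which gives the first two claims. A homomorphism to a finite group kills each copy of $\Hig$, and hence also $x$ and $y$.
\end{proof}

\subsection{Finite theories do not distinguish the $X_k$}

\begin{lemma}\label{lem:Sigma}
Spin surgery on $a_0\subset\Sigma$ yields $S^2\times S^2$. Consequently, every connected spin bordism $W$ satisfies $W\#\Sigma\#(S^2\times S^2)\sim W\#(S^2\times S^2)$.
\end{lemma}

\begin{proof}
We perform the five surgeries on $\#^4(S^1\times S^3)$ in the order $a_0,r_3,r_2,r_1,r_0$. Surgery on $a_0$ removes one summand $S^1\times S^3$. The loop $r_3$ is now homotopic to $a_3^{-1}$, so surgery on it removes a second summand. Likewise $r_2$ becomes $a_2^{-1}$, and then $r_1$ becomes $a_1^{-1}$. We are left with a circle in $S^4$, and spin surgery on it gives $S^2\times S^2$.

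The element $a_0$ dies in every finite quotient of $\pi_1(W\#\Sigma)$. So $(W\#\Sigma)_1\sim(W\#\Sigma)_{a_0}$ by Theorem~\ref{thm:loops}, which is the second claim.
\end{proof}

\begin{prop}\label{prop:invisible}
For every $k$, the manifolds $X_k$ and $K3\#^m(S^2\times S^2)$ are indistinguishable. The same holds after removing an open ball from each.
\end{prop}

\begin{proof}
Carry out all but the $j$-th of the surgeries in Definition~\ref{def:X}. In the fundamental group of the resulting spin manifold, $b_j$ lies in the image of $\Hig$, so it dies in every finite quotient. By Theorem~\ref{thm:loops}, we may replace the loop $z_jb_j^{-1}$ by $z_j$ without changing the value of any finite theory. We do this for $j=1,\dots,m$ in turn.

The surgeries on $z_1=y$ and $z_2=x$ turn $E_k$ into $E_k'$. The other $m-2$ loops are then null-homotopic. Since $m-2\geq1$, repeated use of Lemma~\ref{lem:Sigma} gives
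\[X_k\ \sim\ E_k'\#^{m-2}(S^2\times S^2)\#^m\Sigma\ \sim\ E_k'\#^{m-2}(S^2\times S^2).\]

The manifold $E_k'$ is obtained from the simply connected manifold $E_0'$ by knot surgery along a square zero torus with simply connected complement. Under these hypotheses, Baykur~\cite[Thm~1]{Baykur} shows that $E_k'\#(S^2\times S^2)\cong E_0'\#(S^2\times S^2)$. Together with~\eqref{eq:Wall}, this proves the first claim. Every step applies equally to the punctured manifolds.
\end{proof}

\subsection{An adjunction inequality in the universal cover}
Let $p:\widetilde X_k\to X_k$ be the universal cover. We show that every closed surface in $\widetilde X_k$ can be moved into a closed manifold with a non-zero Seiberg--Witten invariant.

We first describe $\widetilde X_k$. The manifold $X_k$ is obtained from $E_k$ in two steps. First we remove $4m$ pairs of balls and join each pair by a \emph{tube} $S^3\times[0,1]$. Then we perform surgery on $5m$ loops. The tubes and loops correspond to the edges and two-cells of $L$ outside $T^2$. Since $\ZZ^2\to G$ is injective, $\widetilde X_k$ is obtained from a disjoint union $\mathcal E$ of copies of $\widetilde E_k$ by attaching all lifts of the tubes and performing surgery on all lifts of the loops. To each lifted loop we associate its \emph{passage vector}, which records the signed number of times it runs through each lifted tube.

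\begin{lemma}\label{lem:independent}
The passage vectors of the lifted loops are linearly independent.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the preimage of $T^2$ in the universal cover $\widetilde L$. By Lemma~\ref{lem:group}, $\widetilde L$ is contractible and $\mathcal T$ is a disjoint union of planes. Hence $H_2(\widetilde L,\mathcal T)=0$. There are no $3$-cells, so the cellular boundary map $C_2(\widetilde L,\mathcal T)\to C_1(\widetilde L,\mathcal T)$ is injective. This map sends the cell of a lifted loop to its passage vector.
\end{proof}

\begin{prop}\label{prop:adjunction}
Let $F\subset\widetilde X_k$ be a closed connected embedded surface of genus $g\geq1$ with $F\cdot F\geq0$. Then
\[g-1\ \geq\ k\,\bigl|p_*[F]\cdot[T]\bigr|.\]
\end{prop}

\begin{proof}
\emph{Step 1: moving $F$ to a closed manifold.}
The surface $F$ meets only finitely many of the surgery regions $D^2\times S^2$. Let $c_1,\dots,c_s$ be the corresponding lifted loops. Let $\tau_1,\dots,\tau_e$ be the lifted tubes that meet $F$ or the tubular neighbourhood of some $c_i$. Omitting all other tubes and surgeries does not change a neighbourhood of $F$. The parts of $F$ and of the tubular neighbourhoods of the $c_i$ that lie in $\mathcal E$, together with the balls at the ends of the $\tau_j$, lie in the interior of a compact set $C\subset\mathcal E$.

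The set $C$ meets finitely many copies of $\widetilde E_k$. Map each of these copies to $\widetilde E_k$ by a diffeomorphism covering the identity of $E_k$. After composing with suitable deck translations, these maps embed $C$ in the interior of a single block $B$.

Let $S\to E_k$ be the cover pulled back from $\RR^2/d\ZZ^2$. For large $d$, the block $B$ embeds in $S$ and misses a fiber $f_0$. The manifold $S$ is closed and symplectic with $b^+>1$. Its canonical class is dual to
\begin{equation}\label{eq:canonical}
2d^2[f_0]+2k[\widehat T],
\end{equation}
where $\widehat T\subset S$ is the preimage of $T$.

Attach the tubes $\tau_j$ to $B\subset S$, and call the result $B^+\subset S^+$. Since $B$ is simply connected, $H_1(B^+)=\ZZ^e$, and the class of $c_i$ is its passage vector. By Lemma~\ref{lem:independent}, we can choose further framed circles $c_{s+1},\dots,c_e$ in $B^+$ such that $c_1,\dots,c_e$ form a basis of $H_1(B^+;\QQ)$. By general position, the new circles may be taken disjoint from $F$, from $\widehat T$ and from the tubular neighbourhoods of the old ones.

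Let $S'$ be the result of surgery on $S^+$ along $c_1,\dots,c_e$. It contains $F$, $f_0$ and $\widehat T$, and $F$ has the same normal bundle as in $\widetilde X_k$. The surface $F$ is disjoint from $f_0$. Its intersections with $\widehat T$ are its intersections with $p^{-1}(T)$, because the embedding of $C$ covers the identity of $E_k$. Thus, in $S'$,
\begin{equation}\label{eq:intersections}
F\cdot f_0=0,\qquad F\cdot\widehat T=p_*[F]\cdot[T].
\end{equation}

\emph{Step 2: identifying $S'$.}
Choose a ball $\Delta\subset B$ that contains the ends of all the $\tau_j$. Attaching the tubes turns it into a punctured $\#^e(S^1\times S^3)$, which we call $\Delta^+$. The inclusion $\Delta^+\to B^+$ is an isomorphism on fundamental groups, since $B$ is simply connected. So the link $c_1\cup\dots\cup c_e$ can be homotoped, hence isotoped, into $\Delta^+$. It follows that
\[S'\cong S\#Q,\]
where $Q$ is obtained from $\#^e(S^1\times S^3)$ by surgery on a basis of its rational first homology. Then $b_1(Q)=0$ and $\chi(Q)=2$, so $Q$ is a rational homology sphere.

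Because the $c_i$ are rationally independent in $H_1(S^+)$, the inclusions of the link exterior into $S^+$ and into $S'$ both induce isomorphisms on $H_2(-;\QQ)$. They give an identification
\[H_2(S';\QQ)\cong H_2(S^+;\QQ)=H_2(S;\QQ)\]
that is compatible with isotopies of the link. It therefore agrees with the identification coming from $S'\cong S\#Q$. It matches the classes of $f_0$ and $\widehat T$ in $S'$ with their classes in $S$.

\emph{Step 3: the inequality.}
By (SW1) and (SW2), there is a spin$^c$ structure $\fs$ on $S'$ with $\SW_{S',\fs}(1)\neq0$ whose first Chern class is rationally dual to~\eqref{eq:canonical}. By (SW3) and~\eqref{eq:intersections},
\[2g-2\ \geq\ F\cdot F+2k\,\bigl|p_*[F]\cdot[T]\bigr|.\qedhere\]
\end{proof}

\subsection{Proving Theorem~\ref{thm:main}}
For an oriented $4$-manifold $V$, let $\mathfrak g(V)$ be the least $g\geq1$ such that $H_2(V;\ZZ)$ is generated by closed connected embedded surfaces of genus $g$ and non-negative self-intersection. Put $\mathfrak g(V)=\infty$ if there is no such $g$. This is an invariant of the oriented diffeomorphism type.

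\begin{lemma}\label{lem:genus}
We have $k+1\leq\mathfrak g(\widetilde X_k)<\infty$.
\end{lemma}

\begin{proof}
The simply connected manifold $N_k$ lifts to $\widetilde X_k$. So $H_2(\widetilde X_k)$ contains a class $\beta$ of positive square, and the homomorphism $\alpha\mapsto p_*\alpha\cdot[T]$ is non-zero. Every generating set of $H_2(\widetilde X_k)$ therefore contains a class on which this homomorphism does not vanish. Proposition~\ref{prop:adjunction} now gives the lower bound.

The group $G$ has the finite classifying space $L$. By Schanuel's lemma, the cellular $2$-cycles of $\widetilde X_k$ form a finitely generated $\ZZ G$-module, and hence so does $H_2(\widetilde X_k)$. Choose generators $\alpha_1,\dots,\alpha_r$. For large $j$, the classes $\beta$ and $\alpha_i+j\beta$ have positive square, and they still generate. Represent them by connected embedded surfaces, and add handles so that all have the same genus. Their translates under $G$ generate $H_2(\widetilde X_k)$ as an abelian group.
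\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement (1) was shown in Section~\ref{sec:construction}. Statement (3) follows from Proposition~\ref{prop:invisible} and Remark~\ref{rem:gluing}, and statement (4) from Lemma~\ref{lem:group}.

By Lemma~\ref{lem:genus}, the manifolds $\widetilde X_k$ realize infinitely many oriented diffeomorphism types. Each unoriented type accounts for at most two of these. So there is an infinite set of indices $k$ for which the $\widetilde X_k$, and hence also the $X_k$, are pairwise non-diffeomorphic. Restricting the family to these indices gives (2).
\end{proof}

\section{Linear fundamental groups and the congruence subgroup property}\label{sec:linear}

We now construct punctured $3$-torus bundles that have different fundamental groups but are indistinguishable. We attach a symplectic manifold to one summand of a connected sum of such bundles. Neither the homeomorphism type nor any finite theory remembers which summand was used, but the smooth structure does.

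\subsection{Indistinguishable torus bundles}\label{sec:bundles}
Let $\widehat\ZZ$ be the profinite completion of $\ZZ$.

\begin{lemma}\label{lem:matrices}
For every $r$ there are $A_1,\dots,A_r\in\SL_3(\ZZ)$ that are conjugate in $\SL_3(\widehat\ZZ)$, have no eigenvalue of modulus one, and define pairwise non-isomorphic groups $\ZZ^3\rtimes_{A_i}\ZZ$.
\end{lemma}

\begin{proof}
Let $u$ be the real root of $u^3=u+1$. Then $\cO=\ZZ[u]$ is the ring of integers of the complex cubic field $\QQ(u)$. Its units are $\pm u^j$, and $u>1$ has norm $1$. Choose a prime $q>3r$ that splits completely, so that $\cO/q=\FF_q^3$. Put $\lambda=u^{q-1}$, and note that $\lambda\equiv1\pmod q$.

For each $w\in(\FF_q^\times)^3$ with $w_1w_2w_3=1$, let $L_w\subset\cO$ be the preimage of the line $\FF_qw$. This lattice has index $q^2$ and is preserved by $\lambda$. Fix an orientation of $\cO$, and let $A_w\in\SL_3(\ZZ)$ be the matrix of $\lambda$ in an oriented basis of $L_w$. It has one eigenvalue of modulus greater than one and two of modulus less than one.

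Lift $w$ to a unit of norm $1$ in $\cO\otimes\widehat\ZZ$ whose components away from $q$ equal $1$. Multiplication by this unit commutes with $\lambda$ and maps $L_{(1,1,1)}\otimes\widehat\ZZ$ onto $L_w\otimes\widehat\ZZ$. Its matrix in our bases has determinant $1$, since the two lattices have the same index. So all the $A_w$ are conjugate in $\SL_3(\widehat\ZZ)$.

In $\ZZ^3\rtimes_{A_w}\ZZ$, the subgroup $\ZZ^3$ is the kernel of the map to the torsion-free abelianization. An isomorphism between the groups for $w$ and $w'$ therefore conjugates $A_w$ to $A_{w'}^{\pm1}$ in $\GL_3(\ZZ)$. The eigenvalues rule out the exponent $-1$. As $\lambda$ generates $\QQ(u)$, we get $L_{w'}=\xi L_w$ for some $\xi\in\QQ(u)$. Both lattices generate the unit ideal of $\cO$, so $\xi$ is a unit. Hence $w'=\zeta u^jw$ for some $\zeta\in\FF_q^\times$, and taking norms gives $\zeta^3=1$.

Each isomorphism class thus contains at most $3(q-1)$ of the $(q-1)^2$ values of $w$. So there are at least $(q-1)/3\geq r$ classes.
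\end{proof}

Let $T_0$ be the $3$-torus with an open ball removed. Let $\Gamma$ be the group of isotopy classes of diffeomorphisms of $T_0$ that are the identity near the boundary. The action on $H_1$ gives a surjection $\Gamma\to\SL_3(\ZZ)$. We have $\pi_0\mathrm{Diff}^+(T^3)=\SL_3(\ZZ)$ by~\cite{Waldhausen}, so the kernel is a quotient of the fundamental group $\ZZ^3\times\ZZ/2$ of the frame bundle of $T^3$. The factor $\ZZ^3$ is realized by loops of translations and contributes nothing. Thus the kernel has order at most two, and $\Gamma$ is finitely generated.

For $\phi\in\Gamma$, let $C_\phi:\emptyset\to S^1\times S^2$ be its mapping torus.

\begin{prop}\label{prop:bundles}
Let $A,A'\in\SL_3(\ZZ)$ be conjugate in $\SL_3(\widehat\ZZ)$, and let $\phi\in\Gamma$ be a lift of $A$. Then $A'$ has a lift $\phi'$ with $C_{\phi'}\sim C_\phi$.
\end{prop}

\begin{proof}
By the congruence subgroup property~\cite{BLS,Mennicke}, the profinite completion of $\SL_3(\ZZ)$ is $\SL_3(\widehat\ZZ)$. Profinite completion is right exact. So $\widehat\Gamma\to\SL_3(\widehat\ZZ)$ is onto, and its kernel is the image of the finite kernel of $\Gamma\to\SL_3(\ZZ)$. Choose $h\in\widehat\Gamma$ such that $h\phi h^{-1}$ maps to $A'$. Then $h\phi h^{-1}$ is the image of a lift $\phi'\in\Gamma$ of $A'$. This lift lies in the profinite closure of the conjugacy class $\mathcal C$ of $\phi$.

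Let $T_0'\subset T_0$ be the complement of a boundary collar, and let $J\subset S^1$ be an interval. Put $Y=\partial(T_0'\times J)\subset T_0\times S^1$, with corners smoothed. Represent $\psi\in\Gamma$ by a diffeomorphism supported in the interior of $T_0'$. Let it act on one of the two faces $T_0'$ of $Y$, and by the identity elsewhere. This defines a homomorphism $\rho:\Gamma\to\Aut_{\Bord_4}(Y)$, and $C_\psi$ is obtained from $T_0\times S^1$ by regluing $T_0'\times J$ along $\rho(\psi)$.

Conjugate elements of $\Gamma$ have mapping tori that are diffeomorphic relative to the boundary. So Proposition~\ref{prop:closure} applies to $\mathcal C$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:linear}}
We need a symplectic manifold that splits off $S^1\times S^3$ topologically.

\begin{lemma}\label{lem:P}
There is a closed symplectic $4$-manifold $P$ with $\pi_1(P)=\ZZ$, $b^+>1$ and non-zero signature, with the following property. It contains a smooth framed circle $t$ generating $\pi_1(P)$ whose exterior $P^\circ$ is homeomorphic, relative to the boundary, to $P_0\#(S^1\times D^3)$ for a closed simply connected topological $4$-manifold $P_0$.
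\end{lemma}

\begin{proof}
In the product part of $E_0$, take the product of an essential circle in the fiber with the circle $y$ in the base. This is a homologically essential Lagrangian torus, so it becomes symplectic after a perturbation of the form~\cite{Gompf}. Let $P$ be the symplectic sum of $E_0$ and $K3$ along this torus and $f$. Then $\pi_1(P)=\ZZ$, $b_2(P)=48$ and $\sigma(P)=-32$.

Hambleton and Teichner~\cite{HT} show that a closed oriented $4$-manifold with fundamental group $\ZZ$ and $b_2-|\sigma|\geq6$ is homeomorphic to some $P_0\#(S^1\times S^3)$ with $P_0$ simply connected. By Quinn's smoothing of $0$- and $1$-handles~\cite[Sec.~8.1]{FQ}, we may isotope such a homeomorphism to be smooth near $S^1\times\mathrm{pt}$. Let $t$ be the corresponding framed circle in $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $A_1,\dots,A_{2n}$ from Lemma~\ref{lem:matrices}. By Proposition~\ref{prop:bundles}, they have lifts whose mapping tori $C_1,\dots,C_{2n}$ are indistinguishable. Let $M_i=C_i\cup(S^1\times D^3)$ be the closed torus bundle, and let $\gamma_i$ be the core of $S^1\times D^3$. Put $G_i=\pi_1(M_i)=\ZZ^3\rtimes_{A_i}\ZZ$. Neither $A_i$ nor $A_i^2$ has eigenvalue $1$. So both $M_i$ and its double cover $\widehat M_i$, pulled back from the circle, have $b_1=1$ and $b_2=0$.

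We can glue $P^\circ$ to $C_i$ so that $t$ is matched with $\gamma_i$ or with its reverse. The two gluings differ by a fixed diffeomorphism of $S^1\times S^2$ that extends over $S^1\times D^3$. Label them by a sign $\epsilon$, and define
\[V_i^\epsilon=(P^\circ\cup_\epsilon C_i)\ \#\ \mathop{\#}_{j\neq i}M_j .\]

By Lemma~\ref{lem:P}, each $V_i^\epsilon$ is homeomorphic to $P_0\#M_1\#\cdots\#M_{2n}$. Its fundamental group is the free product $\Pi=G_1*\cdots*G_{2n}$ of polycyclic groups. Replacing every $C_j$ by $C_1$ turns $V_i^\epsilon$ into a manifold that does not depend on $i$. By Remark~\ref{rem:gluing}, the manifolds $V_1^\epsilon,\dots,V_{2n}^\epsilon$ are therefore indistinguishable for each fixed $\epsilon$.

It remains to tell $n$ of them apart. Let $h_j:\Pi\to\ZZ/2$ be trivial on $G_l$ for $l\neq j$, and equal to the bundle projection modulo two on $G_j$. The groups $G_l$ are freely indecomposable, non-cyclic and pairwise non-isomorphic. By the Kurosh subgroup theorem, every automorphism of $\Pi$ carries each $G_l$ to a conjugate of itself. A surjection $G_j\to\ZZ$ is unique up to sign, so every automorphism preserves each $h_j$.

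Write $V_i^\epsilon(j)$ for the double cover of $V_i^\epsilon$ defined by $h_j$. A diffeomorphism $V_i^\epsilon\to V_j^\epsilon$ preserves orientation, since the signature is non-zero. It lifts to a diffeomorphism
\begin{equation}\label{eq:covers}
V_i^\epsilon(i)\cong V_j^\epsilon(i).
\end{equation}
For $j\neq i$, the right-hand side contains two copies of $P^\circ\cup_\epsilon C_j$ as connected summands. Its Seiberg--Witten invariants vanish by (SW4).

We claim that for each $i$, the left-hand side has a non-zero invariant for at least one sign $\epsilon$. Let $\widehat P$ be the double cover of $P$, which is symplectic. Let $\hat t\subset\widehat P$ and $\hat\gamma_i\subset\widehat M_i$ be the preimages of $t$ and $\gamma_i$. Put
\[O=\widehat P\ \#\ \widehat M_i\ \#\ \mathop{\#}_{j\neq i}(M_j\#M_j).\]
Gluing two manifolds along the exteriors of circles is the same as forming their connected sum and performing surgery on a band sum of the circles. Hence the two manifolds $V_i^\pm(i)$ are obtained from $O$ by surgery on circles in the classes $\hat t+\hat\gamma_i$ and $\hat t-\hat\gamma_i$, in some order.

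Let $b\in\Lambda^*H_1(O)$ be the product of the classes $\gamma_j$ of all $2(2n-1)$ summands $M_j$. Surgery on these circles and on $\hat\gamma_i$ turns $O$ into the connected sum of $\widehat P$ with rational homology spheres. By (SW1), (SW2) and (SW5), there is a spin$^c$ structure $\fs$ with $\SW_{O,\fs}(\hat\gamma_i\wedge b)=\pm1$. By linearity, at least one of the two numbers $\SW_{O,\fs}((\hat t\pm\hat\gamma_i)\wedge b)$ is non-zero. The claim now follows from (SW5).

One of the two signs $\epsilon$ works for at least $n$ of the $2n$ indices $i$. For these indices, \eqref{eq:covers} is impossible whenever $j\neq i$. So the corresponding manifolds $V_i^\epsilon$ are pairwise non-diffeomorphic.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Atiyah} M. Atiyah, \emph{Topological quantum field theories}, Publ. Math. IH\'ES 68 (1988).
\bibitem{BLS} H. Bass, M. Lazard and J.-P. Serre, \emph{Sous-groupes d'indice fini dans $SL(n,\ZZ)$}, Bull. Amer. Math. Soc. 70 (1964).
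\bibitem{Baykur} R. \.I. Baykur, \emph{Dissolving knot surgered $4$-manifolds by classical cobordism arguments}, arXiv:1704.04491.
\bibitem{Boyer} S. Boyer, \emph{Simply-connected $4$-manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986).
\bibitem{CGHP} F. Costantino, N. Geer, B. Ha\"ioun and B. Patureau-Mirand, \emph{Skein $(3+1)$-TQFTs from non-semisimple ribbon categories}, arXiv:2306.03225.
\bibitem{DHHRS} M. Davis, K. Hayden, J. Huang, D. Ruberman and N. Sunukjian, \emph{Exotic aspherical $4$-manifolds}, arXiv:2411.19400.
\bibitem{DH} T. D\'ecoppet and B. Ha\"ioun, \emph{Invariants of $4$-dimensional $2$-handlebodies from the Temperley--Lieb category in positive characteristic}, arXiv:2512.14849.
\bibitem{DV} E. Dyer and A. Vasquez, \emph{Some small aspherical spaces}, J. Austral. Math. Soc. 16 (1973).
\bibitem{FS} R. Fintushel and R. Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. 134 (1998).
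\bibitem{Freedman} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem{FKNSWW} M. Freedman, A. Kitaev, C. Nayak, J. Slingerland, K. Walker and Z. Wang, \emph{Universal manifold pairings and positivity}, Geom. Topol. 9 (2005).
\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.
\bibitem{Funar} L. Funar, \emph{Torus bundles not distinguished by TQFT invariants}, Geom. Topol. 17 (2013).
\bibitem{Gompf} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem{GM} R. Gompf and T. Mrowka, \emph{Irreducible $4$-manifolds need not be complex}, Ann. of Math. 138 (1993).
\bibitem{GS} R. Gompf and A. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.
\bibitem{GRW} B. Gripaios and O. Randal-Williams, \emph{TQFTs do not detect the Milnor sphere}, arXiv:2601.20828.
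\bibitem{HT} I. Hambleton and P. Teichner, \emph{A non-extended hermitian form over $\ZZ[\ZZ]$}, Manuscripta Math. 93 (1997).
\bibitem{Higman} G. Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. 26 (1951).
\bibitem{KMT} D. Kotschick, J. Morgan and C. Taubes, \emph{Four-manifolds without symplectic structures but with nontrivial Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).
\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994).
\bibitem{Malcev} A. Malcev, \emph{On isomorphic matrix representations of infinite groups}, Mat. Sbornik 8 (1940).
\bibitem{Mennicke} J. Mennicke, \emph{Finite factor groups of the unimodular group}, Ann. of Math. 81 (1965).
\bibitem{MST} J. Morgan, Z. Szab\'o and C. Taubes, \emph{A product formula for the Seiberg--Witten invariants and the generalized Thom conjecture}, J. Differential Geom. 44 (1996).
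\bibitem{Novey} K. Novey, \emph{Failure of ordinary TQFTs to distinguish homotopy type}, arXiv:2610.05480.
\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Higher type adjunction inequalities in Seiberg--Witten theory}, J. Differential Geom. 55 (2000).
\bibitem{Reutter} D. Reutter, \emph{Semisimple $4$-dimensional topological field theories cannot detect exotic smooth structure}, J. Topol. 16 (2023).
\bibitem{RSP} D. Reutter and C. Schommer-Pries, \emph{Semisimple field theories detect stable diffeomorphism}, arXiv:2206.10031.
\bibitem{Stebe} P. Stebe, \emph{Conjugacy separability of groups of integer matrices}, Proc. Amer. Math. Soc. 32 (1972).
\bibitem{Taubes} C. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).
\bibitem{Waldhausen} F. Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).
\bibitem{Wall} C. T. C. Wall, \emph{On simply-connected $4$-manifolds}, J. London Math. Soc. 39 (1964).
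\bibitem{Witten} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).
\end{thebibliography}

\end{document}
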